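# Hyperbolic curves and $p$-adic Lie extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the pro-$p$ Grothendieck conjecture for hyperbolic curves of arbitrary genus over every $p$-adic Lie extension of a $p$-adic field, and in particular over $\mathbf Q_p(\mu_{p^\infty})$. The proof uses Sen's theory and the Alexander modules of the fundamental group, viewed as bounded families of Galois representations.

**Contents.** Introduction. I. Automorphisms of Alexander modules. II. Galois actions and the Grothendieck conjecture. Appendix A. List of notation.

## Introduction

We fix a prime number $p$. If $k$ is a field of characteristic $0$, we write $G_k$ for its absolute Galois group. A *hyperbolic curve* over $k$ is a smooth geometrically connected curve $X$, of genus $g$ and with $r$ geometric points at infinity, such that $e=2g-2+r$ is positive. Let $\Delta_X$ be the maximal pro-$p$ quotient of $\pi_1(X_{\bar k})$, and let $\rho_X:G_k\to\operatorname{Out}(\Delta_X)$ be the outer Galois representation. If $Y$ is a second hyperbolic curve, there is a natural map
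$$\operatorname{Isom}_k(X,Y)\longrightarrow \operatorname{Isom}^{\rm out}_{G_k}(\Delta_X,\Delta_Y) \tag{$*$}$$
to the set of $G_k$-equivariant outer isomorphisms. The *pro-$p$ Grothendieck conjecture* over $k$, in its relative Isom form, asserts that $(*)$ is bijective.

Mochizuki proved this when $k$ is *generalized sub-$p$-adic*, that is, a subfield of a finitely generated extension of $W(\bar{\mathbf F}_p)[1/p]$ [Moc03, Theorem 4.12]. Such a field contains only finitely many $p$-power roots of unity. Our purpose is to allow infinite wild ramification. Say that a Galois extension $L/K$ is *of Lie type* if the Sylow pro-$p$ subgroups of $\operatorname{Gal}(L/K)$ are $p$-adic Lie groups.

**Theorem 1.** *Let $K$ be a generalized sub-$p$-adic field, let $L/K$ be of Lie type, and let $k$ be any subfield of $L$. If $X$ and $Y$ are hyperbolic curves over $k$, then:*

1. *the map $(*)$ is bijective;*
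2. *the same holds with the profinite geometric fundamental groups in place of $\Delta_X$ and $\Delta_Y$.*

If $K/\mathbf Q_p$ is finite, this applies to its cyclotomic, Lubin–Tate and Kummer towers, to its maximal abelian extension, and to the field cut out by any $p$-adic representation of $G_K$. It therefore also applies to the maximal abelian extension of any number field. We deduce it from a finiteness theorem.

**Theorem 2.** *Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$, and let $L/K$ be of Lie type. If $X$ is a hyperbolic curve over $K$, then the centralizer of $\rho_X(G_L)$ in $\operatorname{Out}(\Delta_X)$ is finite.*

Mochizuki's proof recovers the differential forms on $X$ from the Hodge–Tate decomposition. This is impossible over $L$, since $G_L$ may act trivially on the homology of $X$. We use his theorem only at the last step, once Theorem 2 has shown that a $G_L$-equivariant isomorphism is equivariant for an open subgroup of $G_K$.

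To prove Theorem 2, we study the homology of abelian covers as a module over an Iwasawa algebra. If the centralizer moves a piece of homology, a differential argument shows that $G_K$ acts through a Lie group on the corresponding tower of covers. On the other hand, Sen's theory and integrality show that a sufficiently ramified tower with this property has small rank. It follows that the centralizer acts with finite order on the homology of every cover, and a pro-$p$ analogue of a theorem of Hadari [Had15] finishes the proof.

The conjecture goes back to Grothendieck's letter to Faltings [Gro97]. Over finitely generated fields, its profinite form was proved by Nakamura in genus $0$ [Nak90], by Tamagawa for affine curves [Tam97], and by Mochizuki in general [Moc99]. The question of how large the base field can be has been studied since. Stix obtained results in genus $0$ over fields such as $\mathbf Q^{\rm ab}$ [Sti08, §9.6]. Hoshi treated affine curves over Kummer-faithful fields, for isomorphisms assumed to preserve decomposition groups of points [Hos17].

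Most recently, Tsujimura proved the pro-$p$ conjecture in genus $0$ over subfields of rank one valued fields of mixed characteristic whose value group has no nontrivial $p$-divisible element [Tsu26]. His hypothesis allows some fields that we do not treat, but it excludes $\mathbf Q_p(\mu_{p^\infty})$. To our knowledge, the conjecture was open over that field.

## I. Automorphisms of Alexander modules

This chapter contains the algebraic part of the argument. We prove a criterion for an automorphism to be inner, a finiteness result for commuting groups of automorphisms, and three auxiliary lemmas. Galois groups appear only in Chapter II.

### I.1. Alexander modules

Let $\Delta$ be the pro-$p$ geometric fundamental group of a hyperbolic curve. It is free of rank $e+1$ or a surface group of rank $e+2$. Its centre is trivial, and $\operatorname{Aut}(\Delta)$ has an open pro-$p$ subgroup. An open subgroup $U$ is a group of the same kind, with invariant $[\Delta:U]e$, and $U^{\rm ab}$ is torsion-free. If $U$ is normal, then $U^{\rm ab}[1/p]$ contains the regular representation of $\Delta/U$ by the Chevalley–Weil formula.

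Put $T=\Delta^{\rm ab}$. A *lattice quotient* is a quotient $A\simeq\mathbf Z_p^d$ of $T$ with $d\geq1$. Let $\Lambda_A=\mathbf Z_p[[A]]$, with group elements $[a]$ and augmentation ideal $I_A$. Let $\widehat A$ be the group of characters $A\to\bar{\mathbf Q}_p^\times$ of finite order. We shall often use the fact that an element of $\Lambda_A$, or of $\mathbf Z_p[\zeta_{p^n}][[A]]$, which vanishes at all but finitely many points of $\widehat A$ is zero.

Let $U_n=\ker(\Delta\to A/p^nA)$. The *Alexander module* is $M_A=\ker(\Delta\to A)^{\rm ab}=\varprojlim U_n^{\rm ab}$. Fox calculus gives an exact sequence
$$0\to M_A\to N_A\xrightarrow{\ \partial\ } I_A\to0,\qquad N_A=\Lambda_A\otimes_{\mathbf Z_p[[\Delta]]}I_\Delta,$$
where $I_\Delta$ is the augmentation ideal of $\mathbf Z_p[[\Delta]]$ (see [Iha86] for the pro-$p$ setting). We have $N_A/I_AN_A=T$. The module $N_A$ is either free, or the quotient of a free module by one vector whose coordinates generate $I_A$.

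Hence $M_A$ is locally free of rank $e$ outside the zero set of $I_A$. Its fibre at a nontrivial $\chi\in\widehat A$ is
$$V_\chi=H_1(\Delta,\mathbf Q_p(\chi)).$$
If $\Delta/U$ is finite abelian, then $U^{\rm ab}[1/p]$ is the sum of $V_1=T[1/p]$ and of the $V_\chi$, where $\chi$ runs through the nontrivial characters of $\Delta/U$ up to conjugacy.

An automorphism of $\Delta$ preserving the kernel of $\Delta\to A$ acts semilinearly on $M_A$ and $N_A$. Conjugation by $\delta\in\Delta$ acts on $M_A$ by $[\delta]$.

Write $R=\Lambda_A[1/p]$, $\mathfrak m=I_AR$ and $M=M_A[1/p]$.

**Lemma I.1.1.** *If $d\geq4$, then $M$ is reflexive. If moreover $A=T$, every endomorphism $f$ of $M$ extends to $N_A[1/p]$, the extension acts on $\mathfrak m$ by some $c\in R$, and the characteristic polynomial of $f$ is congruent to $(Y-c)^e$ modulo $\mathfrak m$. In that case $M$ is indecomposable.*

*Proof.* The ring $R$ is regular, and $N=N_A[1/p]$ has depth at least $d-1\geq3$ at $\mathfrak m$. Thus $M$ has depth at least $2$ at $\mathfrak m$. It is locally free elsewhere, so it is reflexive.

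We also have $\operatorname{Ext}^1_R(\mathfrak m,N)=\operatorname{Ext}^2_R(R/\mathfrak m,N)=0$. So $f$ extends to $N$, and it induces on $\mathfrak m$ an element $c$ of $\operatorname{End}(\mathfrak m)=R$.

If $A=T$, lift this extension to a free cover $R^d\to N$. Since $\partial$ induces an isomorphism $R^d/\mathfrak mR^d\simeq\mathfrak m/\mathfrak m^2$, the lift is congruent to $c$ modulo $\mathfrak m$. The characteristic polynomial of $f$, computed on the generic fibre, divides that of the lift. This gives the congruence, which rules out nontrivial idempotents. ∎

### I.2. Automorphisms of finite order on the fibres

We use Monsky's theorem [Mon81, Lemma 1.5 and Theorem 2.6]. It says that the zero set in $\widehat B$ of an element of $\mathbf Z_p[[B]]$, with $B\simeq \mathbf Z_p^m$, is a finite union of sets defined by equations $\omega(b_i)=\zeta_i$, where $b_i\in B$ and $\zeta_i\in\mu_{p^\infty}$.

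**Proposition I.2.1.** *Let $A$ be a lattice quotient of rank $d\geq4$, and let $z\in\operatorname{Aut}(\Delta)$ induce the identity on $A$. Suppose that $z$ has finite order on $V_\chi$ for all but finitely many $\chi\in\widehat A$. Then there are $q\geq1$, elements $a_i\in A$ and a decomposition $M=\bigoplus M_i$ such that $z^q=[a_i]$ on $M_i$.*

*Proof.* Replacing $z$ by a power, we may assume that it lies in a pro-$p$ group. Choose a monic polynomial in $\Lambda_A[Y]$ which annihilates $z$ on $M_A$, and regard it as an element of $\mathbf Z_p[[A\oplus\mathbf Z_p]]$. Its zero set in $\widehat A\times\mu_{p^\infty}$ has finite fibres over $\widehat A$. By Monsky's theorem, this set is covered by finitely many sets $\{(\chi,y):\chi(a)y^b=\zeta\}$ with $b\neq0$.

Hence there are $q$ and distinct $a_i\in A$ such that, for almost all $\chi$, the eigenvalues of $B=z^q$ on $V_\chi$ are among the $\chi(a_i)$. Since $B$ is semisimple on these fibres, $\prod_i(B-[a_i])$ vanishes on them, and therefore on $M$.

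It remains to show that the spectral projectors of $B$ preserve $M$. By reflexivity, we can check this at a prime $(\pi)$ of height one, and we may assume that $\pi$ divides some $[a_i]-[a_j]$ with $i\ne j$. These differences are squarefree in $R$, and their prime factors are cyclotomic polynomials in $[b]$ with $b\in A$ primitive. In particular, the characters of finite order are dense in the zero set of $\pi$, even after removing finitely many.

Let $J$ index representatives of the $[a_i]$ modulo $\pi$. Then $M_{(\pi)}=\bigoplus_{j\in J}M^{(j)}$, where $M^{(j)}$ is killed by the product of those $B-[a_i]$ for which $[a_i]\equiv[a_j]$. Semisimplicity on the fibres shows that $\prod_{j\in J}(B-[a_j])$ vanishes modulo $\pi$. Thus $(B-[a_j])/\pi$ is an endomorphism of $M^{(j)}$.

This endomorphism is annihilated by a polynomial with roots $([a_i]-[a_j])/\pi$. These roots are distinct modulo $\pi$, because the differences of the $[a_i]$ are squarefree. So it is diagonalizable over $R_{(\pi)}$, and so is $B$. ∎

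**Proposition I.2.2.** *Let $\Delta_0\subset\Delta$ be an open characteristic subgroup of rank at least $4$. Suppose that $z\in\operatorname{Aut}(\Delta)$ is trivial on $\Delta_0^{\rm ab}$ and has finite order on $U^{\rm ab}$ for every open characteristic subgroup $U$. Then $z$ is inner.*

*Proof.* Let $\Delta_{n+1}$ be the Frattini subgroup of $\Delta_n$. We show by induction that $z$ becomes trivial on $\Delta_n^{\rm ab}$ after composition with an inner automorphism. Such a composition does not affect the finite order hypothesis.

Suppose that $z$ is trivial on $\Delta_n^{\rm ab}$. Apply the preceding results to the group $\Delta_n$ and to $A=\Delta_n^{\rm ab}$. They show that $z^q=[a]$ on $M$ for some $q$ and $a$, and that the characteristic polynomial of $z$ is congruent to $(Y-1)^e$ modulo $\mathfrak m$.

After completing at $\mathfrak m$ and adjoining roots of unity, $Y^q-[a]$ splits with roots that are distinct modulo $\mathfrak m$. So $z$ is a scalar $c\in R$, with $c^q=[a]$ and $c\equiv1 \bmod\mathfrak m$. Since $\Lambda_A$ is normal, $c\in\Lambda_A$. In $I_A/I_A^2=A$ we find $a=qb$, where $b$ is the class of $c-1$. It follows that $c=[b]$.

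After composition with an inner automorphism of $\Delta_n$, the automorphism $z$ is therefore trivial on both $A$ and $M_A$. It is then unipotent on $\Delta_{n+1}^{\rm ab}$. As it has finite order there, it is trivial. This completes the induction.

The group $\Delta/\Delta_n$ acts faithfully on $\Delta_n^{\rm ab}$, so an automorphism trivial on $\Delta_n^{\rm ab}$ is trivial on $\Delta/\Delta_n$. Hence $z$ is inner on every $\Delta/\Delta_n$, and it is inner by compactness. ∎

**Remark I.2.3.** For discrete free groups, the existence of a cover on whose homology an outer automorphism of infinite order has infinite order is Hadari's theorem [Had15]. His proof also specializes Magnus matrices at roots of unity.

### I.3. Invariants of a group of automorphisms

The argument of this section plays boundedness against logarithms, and then descends a linear relation to the field of constants. This technique is used for $(\varphi,\Gamma)$-modules in [Ber05, §§I.3–I.4]. The first lemma is also close to Chai's rigidity theorem [Cha08].

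**Lemma I.3.1.** *Let $z_1,\dots,z_s\in\operatorname{GL}(T)$ be congruent to $1$ modulo $p^2$, and let $T_0$ be their common fixed submodule. Their fixed field in $\operatorname{Frac}\Lambda_T$ is $\operatorname{Frac}\mathbf Z_p[[T_0]]$.*

*Proof.* Choose a basis $(t_j)$ of $T$ whose first $l$ elements form a basis of $T_0$, and put $x_j=[t_j]-1$. A linear form $\phi$ on $T$ defines a derivation $\partial_\phi$ of $\Lambda_T$ by $\partial_\phi[a]=\phi(a)[a]$. Let $\phi_{ij}$ be the $j$-th coordinate of $\log z_i\in\operatorname{End}(T)$. On $\mathbf Q_p[[x_1,x_2,\dots]]$, the operator $\log z_i$ is the derivation $\sum_j\log(1+x_j)\,\partial_{\phi_{ij}}$.

If $f=a/b$ is invariant, we therefore have
$$\sum_j c_{ij}\log(1+x_j)=0,\qquad c_{ij}=b\,\partial_{\phi_{ij}}a-a\,\partial_{\phi_{ij}}b\in\Lambda_T.$$
This is an identity of analytic functions on the open unit polydisc. At a point $\chi\in\widehat T$, the logarithms vanish and their differentials are independent. So $c_{ij}(\chi)=0$ for all $\chi$. As $c_{ij}$ is bounded, it is zero.

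The $\phi_{ij}$ span the annihilator of $T_0$ over $\mathbf Q_p$. Thus $\partial f/\partial x_j=0$ for all $j>l$, which proves the lemma. ∎

**Proposition I.3.2.** *Let $Z$ and $H$ be closed subgroups of $\operatorname{Aut}(\Delta)$ which commute modulo inner automorphisms. Let $A$ be an $H$-stable lattice quotient in which every vector of $T$ with finite $Z$-orbit maps to $0$. Then the image of $H$ in $\prod_n\operatorname{GL}(U_n^{\rm ab})$ is a $p$-adic Lie group.*

*Proof.* Let $T_0$ be the set of vectors with finite $Z$-orbit. It is the fixed submodule of finitely many $z_i\in Z$ which are trivial on $T/p^2T$.

Let $H_1$ be the kernel of the action of $H$ on $T$. For $h\in H_1$, write $z_ihz_i^{-1}=\operatorname{Inn}(\delta_i(h))\,h$. The classes of the $\delta_i(h)$ define continuous homomorphisms $H_1\to T$. Let $H_2$ be their common kernel. Both $H/H_1$ and $H_1/H_2$ are Lie groups, so it suffices to treat $H_2$.

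The group $H_2$ acts on $M_T$ through the algebra $\mathcal E$ of $\Lambda_T$-linear endomorphisms which commute with the $z_i$. Any $e^2+1$ elements $f_j\in\mathcal E$ are dependent over $\operatorname{Frac}\Lambda_T$. Take a shortest relation, with one coefficient equal to $1$. Applying the $z_i$ and subtracting shows that its coefficients are invariant. By Lemma I.3.1, we obtain a nontrivial relation $\sum a_jf_j=0$ on the generic fibre, with $a_j\in\mathbf Z_p[[x_1,\dots,x_l]]$.

Choose a monomial of least degree occurring in the $a_j$, and let $b_j\in\mathbf Z_p$ be its coefficient in $a_j$. At a nontrivial $\chi\in\widehat A$, the module $M_T$ is locally free, and $x_1,\dots,x_l$ are part of a regular system of parameters. Extracting the coefficient of our monomial gives $\sum b_jf_j=0$ on $V_\chi$.

The $b_j$ do not depend on $\chi$. So the image of $\mathcal E$ in $\prod_{1\neq\chi\in\widehat A}\operatorname{End}(V_\chi)$ spans a $\mathbf Q_p$-algebra of dimension at most $e^2$. The image of $H_2$ is a compact subgroup of its group of units, hence a Lie group. ∎

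### I.4. Three lemmas

Let $C\supset\bar{\mathbf Q}_p$ be a complete algebraically closed valued field. Let $\mathcal O_A$ be the ring of analytic functions over $C$ on the open polydisc of continuous characters of $A$. Given $\psi\in\widehat A$ and a $\mathbf Z_p$-linear map $\lambda:A\to C$, let
$$\pi_{\psi,\lambda}:\mathcal O_A\to C[[y]]$$
be the Taylor expansion along $y\mapsto\psi\exp(y\lambda)$. The first lemma is an elementary form of a connectedness property of Fargues' analytic $p$-divisible groups [Far19].

**Lemma I.4.1.** *If $\pi_{\psi,\lambda}(F)$ is constant, then $F(\psi\chi)=F(\psi)$ for every $\chi\in\widehat A$ which is trivial on $\ker\lambda$.*

*Proof.* By Amice's theorem [ST01, §2], there is a locally analytic distribution $\mu$ on $A$ such that $F(\omega)=\int\omega\,d\mu$. The hypothesis says that
$$\int\psi\cdot(f\circ\lambda)\,d\mu=f(0)F(\psi)$$
for every polynomial $f$.

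The character $\chi$ is a locally constant function on the compact group $\lambda(A)$. For a small closed disc $D_0$ around $0$, it extends to a function on $D=\lambda(A)+D_0$ which is constant on each of the finitely many discs $b_i+D_0$ making up $D$.

The affinoid $D$ is defined by a single inequality $|\prod_i(y-b_i)|\leq\varepsilon$, so polynomials are dense in $\mathcal O(D)$. Composition with $\lambda$ is continuous from $\mathcal O(D)$ to locally analytic functions on $A$. The displayed identity therefore holds for every $f\in\mathcal O(D)$, and in particular for the extension of $\chi$. ∎

The second lemma is a standard fact about the Boolean cube.

**Lemma I.4.2.** *Every function on a nonempty subset $B$ of $\{0,1\}^s$ is given by a polynomial of degree at most $\log_2|B|$.*

*Proof.* If $|B|>1$, choose a coordinate $x$ which is not constant on $B$, and let $B_i=B\cap\{x=i\}$. Replacing $x$ by $1-x$ if necessary, assume that $|B_1|\leq|B|/2$. By induction, interpolate the function on $B_0$ by $f_0$, and the remaining error on $B_1$ by $f_1$. Then take $f_0+xf_1$. ∎

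**Lemma I.4.3.** *Let $Q$ be a finite abelian group killed by $p^n$, with a subgroup $Q_1$. Let $\partial:P\to I_Q$ be a surjection from a finite free $\mathbf Z_p[Q]$-module onto the augmentation ideal. Suppose that $v\in\operatorname{End}_{\mathbf Z_p[Q]}(P)$ and $a\in\mathbf Z_p$ satisfy $\partial v=a\partial$ and $v(\ker\partial)\subset P^{Q_1}$. Then $|Q_1|$ divides $p^na$.*

*Proof.* The map $v$ induces $s:I_Q\to P/P^{Q_1}$. The obstruction to lifting $s$ to $P$ lies in $\operatorname{Ext}^1(I_Q,P^{Q_1})=H^2(Q,P^{Q_1})$. By Shapiro's lemma, this is a sum of copies of $H^2(Q_1,\mathbf Z_p)=\operatorname{Hom}(Q_1,\mathbf Q_p/\mathbf Z_p)$, so it is killed by $p^n$.

Thus $p^ns$ lifts to $P$. Since $H^1(Q,P)=0$, the lift has the form $t\mapsto tb$ with $b\in P$. Applying $\partial$, we find $\chi(\partial b)=p^na$ for every character $\chi$ which is nontrivial on $Q_1$.

The element $p^na-\partial b$ of $\mathbf Z_p[Q]$ is therefore $Q_1$-invariant. Its augmentation, which is $p^na$, is divisible by $|Q_1|$. ∎

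## II. Galois actions and the Grothendieck conjecture

We now apply Chapter I to the Galois action on $\Delta_X$. We first show that most fibres $V_\chi$ have no étale part. We then bound the rank of the towers on which Galois acts through a Lie group, and deduce the two theorems.

Until §II.4, $K$ is a complete discretely valued field of characteristic $0$ whose residue field $\kappa$ is algebraically closed of characteristic $p$. We put $G=G_K$ and $C=\widehat{\bar K}$. The curve $X=\bar X\setminus S$ is hyperbolic over $K$, and $\Delta=\Delta_X$. We replace $K$ by finite extensions when needed. In particular, we fix a point $x\in X(K)$, so that $G$ acts on $\Delta$.

### II.1. The homology of ramified cyclic covers

Call a $p$-adic representation of an open subgroup of $G$ *positive* if it has no trivial subquotient on any open subgroup. We use three known results.

**(a) Sen's theorem** [Sen73], [Ser79, §1]. Let $W$ be a Hodge–Tate representation, and let $\Theta\in\operatorname{End}(W\otimes C)$ act by $i$ in weight $i$, where $\mathbf Q_p(1)$ has weight $1$. The Lie algebra of the image of $G$ is algebraic. It is the smallest $\mathbf Q_p$-subspace of $\operatorname{End}(W)$ whose $C$-span contains $\Theta$. The homology of a curve has weights $0$ and $1$, so there $\Theta$ is an idempotent.

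**(b) The étale quotient.** Let $\mathcal X$ be a semistable model of $\bar X$, and put $T^\circ=\ker(T\to H_1^{\text{ét}}(\mathcal X_\kappa,\mathbf Z_p))$. This does not depend on $\mathcal X$. The group $G$ acts on $T/T^\circ$ through a finite quotient, and $T^\circ[1/p]$ is nonzero and positive. Indeed, $T^\circ$ is an extension of the Tate module of the formal group of the semi-abelian Jacobian by copies of $\mathbf Z_p(1)$ [SGA7, Exposé IX], and the Tate module of a connected $p$-divisible group is positive [Tat67].

**(c) The Hodge–Tate map.** Let
$$\theta:\operatorname{Hom}(T,\mathbf Z_p(1))\to H^0(\bar X_C,\Omega^1(\log S))$$
be the Hodge–Tate map. By (a) and (b), its kernel consists of the maps which vanish on $T^\circ$. If $\lambda$ modulo $p^n$ is the Kummer class of a rational function $f_n$, then $\theta(\lambda)=\lim df_n/f_n$; see [Col84], [CDN22] and [Sch13, Lemma 3.24].

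At a point $w$ of type 2 of the Berkovich curve $\bar X_C^{\rm an}$, put $\|a\,dy\|_w=|a(w)|$, where $y$ lifts a separating element of the residue field. Then $\|dh/h\|_w\leq1$ for every $h\neq0$. Since $f_{n+1}/f_n$ is a $p^n$-th power, we get
$$\|\theta(\lambda)-df_n/f_n\|_w\leq|p|^n. \tag{1}$$

Choose $\mathcal X$ so that the points of $S$ specialize to distinct smooth points, and let $\Gamma_0\subset\bar X_C^{\rm an}$ be its skeleton. For $S'\subset S$, let $\Gamma(S')$ be the union of $\Gamma_0$ and the closed segments joining it to the points of $S'$. It is a deformation retract of $\bar X_C^{\rm an}$, and its complement is a disjoint union of open discs [BPR13]. The next two statements use methods of Raynaud [Ray90] and Lepage [Lep13].

**Lemma II.1.1.** *Consider a connected cover of $\bar X_C$ which is étale outside $S'$ and whose Galois closure has $p$-power degree. The preimage of $\Gamma(S')$ in this cover is connected.*

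*Proof.* We may assume that the cover is Galois. If the preimage is disconnected, the stabilizer of a component lies in a normal subgroup of index $p$. We obtain a connected cyclic cover of degree $p$ which is split at every point of $\Gamma(S')$.

On a complementary disc, this cover is given by the $p$-th root of a unit $f$. It splits near the boundary, so $f=h^p$ on an outer annulus. On a closed subannulus, factor $h$ as a power of the coordinate, times a unit on the disc it bounds, times a unit on the exterior disc with value $1$ at infinity. This factorization is unique, so the first and third factors are trivial. Thus $f$ is a $p$-th power on every smaller disc.

The cover is therefore split at every point, so it is a topological covering. It is trivial over a deformation retract, hence trivial, a contradiction. ∎

**Proposition II.1.2.** *There is an integer $n_0$ such that $V_\chi$ is positive for every $\chi\in\widehat T$ which is nontrivial on $p^{n_0}T^\circ$.*

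*Proof.* For a nonzero logarithmic form $\omega$, the infimum of $\|\omega\|_w$ over the type 2 points of $\Gamma_0$ is positive. It is a locally constant function of $\omega\neq0$. By compactness, there is $c_0>0$ such that
$$\|\theta(\lambda)\|_w\geq c_0\,\|\lambda|_{T^\circ}\|$$
for all $\lambda$ and all such $w$. Choose $n_0$ with $|p|^{n_0}\leq c_0$.

Let $\chi$ be as in the statement, of order $p^n$, and lift it to $\lambda:T\to\mathbf Z_p(1)$. Let $\bar Y\to\bar X_C$ be the associated cyclic cover, obtained by adjoining $f^{1/p^n}$. Let $S'$ be its branch locus, and let $\tau$ be a deck transformation of order $p$.

We claim that the inertia group above each type 2 point $w\in\Gamma(S')$ is nontrivial, and hence contains $\tau$. Otherwise $f$ would be a $p^n$-th power in an unramified extension of $\mathcal H(w)$.

- If $w\in\Gamma_0$, this gives $\|df/f\|_w\leq|p|^n$. That contradicts (1), because $\|\theta(\lambda)\|_w>c_0|p|^{n-n_0}\geq|p|^n$.
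- If $w\notin\Gamma_0$ lies on the segment leading to $s\in S'$, scale $f$ so that $|f(w)|=1$. The order of its reduction in the direction of $s$ is congruent to $\operatorname{ord}_sf$ modulo $p^n$, so it is not divisible by $p^n$. The reduction is then not a $p^n$-th power in any separable extension.

This proves the claim.

Let $\Gamma_Y$ be the preimage of $\Gamma(S')$. Take a semistable model $\mathcal Y$ of $\bar Y$ which is stable under the deck group and has a vertex in $\Gamma_Y$. Let $E\subset\mathcal Y_\kappa$ be the union of the components whose vertices lie in $\Gamma_Y$. By the claim, $\tau$ acts trivially on $E$. Since $\Gamma_Y$ is connected, it contains a boundary vertex of every residue class that it meets. So $\Gamma_Y$ specializes into $E$.

A connected étale $\mathbf Z/p$-cover of $\mathcal Y_\kappa$ lifts to a connected étale cover of $\bar Y$. If it were split over $E$, the preimage of $\Gamma_Y$ would be disconnected, contrary to Lemma II.1.1. Thus restriction to $E$ is injective on $H^1(\mathcal Y_\kappa,\mathbf F_p)$, and hence on $H^1(\mathcal Y_\kappa,\mathbf Z_p)$.

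It follows that $\tau$ acts trivially on $H_1(\mathcal Y_\kappa,\mathbf Q_p)$. As $\tau-1$ is invertible on $V_\chi$, the space $V_\chi$ maps to zero in this group. It is positive by (b), applied to the cover. ∎

We call the characters of Proposition II.1.2 *generic*. There are generic characters of arbitrarily large order. If $A$ is a $G$-stable lattice quotient with $A[1/p]$ positive, then $T^\circ$ has open image in $A$, so all but finitely many elements of $\widehat A$ are generic.

### II.2. Towers with analytic Galois action

This section is devoted to the following bound.

**Proposition II.2.1.** *Let $A$ be a $G$-stable lattice quotient of rank $d$ such that $A[1/p]$ is positive and semisimple. If the image of $G$ in $\prod_n\operatorname{GL}(U_n^{\rm ab})$ is a $p$-adic Lie group, then*
$$d\leq2+\log_2(e+1).$$

Put $W_n=\mathbf Q_p(1)\oplus U_n^{\rm ab}[1/p]$. The image $\mathcal G$ of $G$ in $\prod\operatorname{GL}(W_n)$ is a Lie group, with Lie algebra $\mathfrak g$. The image $\bar{\mathfrak g}$ of $\mathfrak g$ in $\operatorname{End}(W_n)$ is independent of $n$ for large $n$. By (a), it is the Lie algebra of the connected algebraic monodromy group of $W_n$. These groups are related by isogenies, and we let $\mathbf G$ be one of them.

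Write $A[1/p]=\bigoplus A_j$ with the $A_j$ simple $\bar{\mathfrak g}$-modules. Let $\widehat A_j\subset\widehat A$ consist of the characters trivial on the kernel of $A\to A_j$. These infinite subgroups generate $\widehat A$.

Let $\Omega\subset\bar{\mathfrak g}_C$ be the set of all $\operatorname{Ad}(\gamma)(\sigma\Theta)$, where $\gamma\in\mathbf G(C)$ and $\sigma$ is an abstract field automorphism of $C$ over $\mathbf Q_p$. The span of the $\sigma\Theta$ is defined over $\mathbf Q_p$, so $\Omega$ spans $\bar{\mathfrak g}_C$ by (a). If $W$ is a $\bar{\mathfrak g}$-subquotient of some $W_n$, every element of $\Omega$ acts on $W_C$ as an idempotent of the same rank as $\Theta$.

Given a maximal torus $\mathbf S$ of $\mathbf G_C$, put
$$\Sigma=\Omega\cap\operatorname{Lie}\mathbf S,\qquad\mathfrak t=\operatorname{span}_C\Sigma,\qquad\nu=\sum_{\vartheta\in\Sigma}\vartheta.$$
The set $\Sigma$ consists of commuting idempotents, so it is finite. We regard the weights of $\mathfrak t$ in $W_C$ as elements of $\{0,1\}^\Sigma$.

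**Lemma II.2.2.** *One can choose $\mathbf S$ so that the following hold.*

1. *If $W$ is positive, then $0$ is not a weight of $W_C$.*
2. *For each $j$ and each $\vartheta\in\Sigma$, some weight $\alpha$ of $A_{j,C}$ satisfies $\alpha(\vartheta)=1$.*
3. *For each weight $\alpha$ of $A_{j,C}$, there is a linear form $\lambda$ on $A_{j,C}$ which is injective on $A_j$ and satisfies $\lambda\circ\eta=\alpha(\eta)\lambda$ for all $\eta\in\mathfrak t$.*

*Proof.* The element $\nu$ is invariant under the Weyl group, so its image in the reductive quotient is central. It therefore acts by a scalar on every simple subquotient $W'$ of $W_C$. If $W$ is positive, some element of $\Omega$ acts nontrivially on $W'$. This element is semisimple, so it is conjugate to an element of $\Sigma$. The trace of $\nu$ on $W'$ is then a positive integer, which proves (1).

By (a), $\Theta$ is nonzero on $A_{j,C}$. So is every $\vartheta\in\Sigma$, which proves (2).

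For (3), start with a torus defined over $\bar{\mathbf Q}_p$. For each $j$ and $\alpha$, choose a nonzero linear form $\lambda$ of the required weight, also defined over $\bar{\mathbf Q}_p$. Since $C$ has infinite transcendence degree over $\bar{\mathbf Q}_p$, there is a point $\gamma\in\mathbf G(C)$ which is generic over $\bar{\mathbf Q}_p$. If $a\in A_j$ and $\lambda(\gamma a)=0$, then $\lambda$ vanishes on $\mathbf Ga$, so $a=0$ by simplicity. Replace $\mathbf S$ by $\gamma^{-1}\mathbf S\gamma$ and each $\lambda$ by $\lambda\circ\gamma$. ∎

We next realize the Lie algebra action by matrices. Let $\Delta^*$ be the pro-$p$ geometric fundamental group of $X\setminus\{x\}$, based at a rational tangent vector at $x$. It is free of rank $e+2$. The group $G$ acts on it, and acts on the loop around $x$ by the cyclotomic character. The module
$$P=\Lambda_A\otimes_{\mathbf Z_p[[\Delta^*]]}I_{\Delta^*}$$
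is free, with a semilinear action of $G$ and a surjection $\partial:P\to I_A$. It has a $G$-stable filtration with graded pieces
$$\Lambda_A(1),\qquad M_A,\qquad I_A, \tag{2}$$
listed from sub to quotient. These pieces are locally free at every $\chi\neq1$, and $G$ acts on each of them through $\mathcal G$.

Let $\mathfrak n$ be the maximal ideal of $\Lambda_A$. Choose elements $g_i\in G$ which act trivially on $\mathfrak n/\mathfrak n^2$ and on $P/\mathfrak nP$, and whose logarithms form a basis of $\mathfrak g$. Then
$$(g_i-1)^mP\subset\mathfrak n^mP\qquad(m\geq0). \tag{3}$$
Hence the series $\log g_i$, applied to an element of $P$, converges in $\mathcal O_A\otimes P$.

For $\eta=\sum c_i\log g_i\in\mathfrak g_C$, let $\nabla_\eta$ be the corresponding combination of these operators. Let $B_\eta\in \operatorname{M}_{e+2}(\mathcal O_A)$ give its effect on a fixed basis of $P$. The operator $\nabla_\eta$ satisfies the Leibniz rule for the derivation $[a]\mapsto\log[\eta a]\cdot[a]$, where $\log[\,\cdot\,]$ is extended $C$-linearly. On the completions of the pieces (2) at points of $\widehat A$, the map $\eta\mapsto\nabla_\eta$ is the action of the Lie algebra $\mathfrak g_C$.

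For $\chi\neq1$, let $\operatorname{wt}(\chi)$ be the multiset of the $e$ weights of $\mathfrak t$ in $V_\chi\otimes_{\mathbf Q_p(\chi)}C$.

**Lemma II.2.3.** *The multiset $\operatorname{wt}(\chi)$ is the same for all generic $\chi\in\widehat A$.*

*Proof.* First let $\psi$ and $\psi\chi$ be generic, with $\chi\in\widehat A_j$. Let $\alpha$ be a weight of $A_{j,C}$, and take $\lambda$ as in Lemma II.2.2(3). Note that $\alpha(\nu)\neq0$. Let $\xi\in\mathfrak t$ satisfy $\alpha(\xi)=0$. Lift $\nu$ to $\nu'\in\mathfrak g_C$. Since $[\nu,\xi]=0$, we can lift $\xi$ to an element $\xi'$ killed by a power of $\operatorname{ad}\nu'$.

Base change along $\pi_{\psi,\lambda}$ turns the pieces (2) into free $C[[y]]$-modules. On them, $\nabla_{\xi'}$ is linear, and $\nabla_{\nu'}$ satisfies the Leibniz rule for
$$D=\alpha(\nu)\,y\,\frac{d}{dy}.$$
For a linear endomorphism $f$ of such a module, we have $D\operatorname{tr}f=\operatorname{tr}[\nabla_{\nu'},f]$. So the trace of $\nabla_{\xi'}^m$ on each piece is killed by a power of $D$, and is therefore constant.

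Thus $\pi_{\psi,\lambda}(\operatorname{tr}B_{\xi'}^m)$ is constant for all $m$. By Lemma I.4.1, the matrices $B_{\xi'}(\psi)$ and $B_{\xi'}(\psi\chi)$ have the same eigenvalues. The first and last pieces of (2) contribute the same eigenvalues at both points. As $\xi\in\ker\alpha$ is arbitrary, $\operatorname{wt}(\psi)$ and $\operatorname{wt}(\psi\chi)$ have the same restriction to $\ker\alpha$.

Regard the difference of the two multisets as an integer-valued function on $\{0,1\}^\Sigma$. We have shown that its sum along every line in the direction $\alpha$ is zero. If it is nonzero, choose a point $\beta$ of its support with as few coordinates equal to $1$ as possible. The support contains another point $\beta+c\alpha$, necessarily with $c=\pm1$, and minimality forces $c=1$. So $\beta$ vanishes wherever $\alpha$ equals $1$.

This holds for every weight $\alpha$ of $A_{j,C}$, so $\beta=0$ by Lemma II.2.2(2). That contradicts Lemma II.2.2(1), since $V_\psi$ and $V_{\psi\chi}$ are positive. Hence $\operatorname{wt}(\psi)=\operatorname{wt}(\psi\chi)$.

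Finally, any two generic characters are joined by a chain whose steps lie in the groups $\widehat A_j$. Multiplying the chain by an element of $\widehat A_1$ of large order makes all its terms generic. The new endpoints are one step away from the original ones. ∎

*Proof of Proposition II.2.1.* Lemma I.4.2 gives a polynomial $u$ in variables indexed by $\Sigma$, of degree $r\leq\log_2(e+1)$, which equals $1$ at $0$ and vanishes on the common generic weights. Lift each $\vartheta\in\Sigma$ to $\vartheta'\in\mathfrak g_C$, fix an ordering of the variables, and pick $\vartheta_0\in\Sigma$. Put
$$v=(1-\nabla_{\vartheta_0'})\cdot u\big((\nabla_{\vartheta'})_{\vartheta\in\Sigma}\big).$$
This is a noncommutative polynomial in the $\log g_i$, of degree at most $r+1$ and with constant term $1$. At a generic $\chi$, the kernel of $\partial$ in the fibre of $P$ is an extension of $V_\chi\otimes C$ by $C(1)$. The factor $u$ kills the quotient and the other factor kills $C(1)$, so $v$ kills this kernel.

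Choose $n_1$ such that every character nontrivial on $p^{n_1}A$ is generic. For $n\geq n_1$, put
$$Q=A/p^nA,\qquad Q_1=p^{n_1}Q,\qquad P_n=P\otimes_{\Lambda_A}\mathbf Z_p[Q].$$
Since the $g_i$ have finite order on $Q$, the operators $\log g_i$ on $P_n[1/p]$ are $Q$-linear and satisfy $\partial\circ\log g_i=0$. Therefore
$$\partial v=\partial,\qquad v(\ker\partial)\subset P_n^{Q_1}\otimes C.$$
Apply to the coefficients of $v$ a $\mathbf Q_p$-linear map $C\to\mathbf Q_p$ sending $1$ to $1$. This preserves both properties for all $n$, so we may assume that $v$ has coefficients in $\mathbf Q_p$.

The ideal $\mathfrak n^{dp^n}$ kills $P_n/p$. If $p^{c_1}\geq d$, then (3) shows that $g_i^{p^{n+c_1}}$ is trivial on $P_n/p$. Its $p$-th power is trivial modulo $p^2$, so $p^{n+c_1+1}\log g_i$ preserves $P_n$. Consequently $p^{(r+1)n+c_2}v$ preserves $P_n$, for a constant $c_2$ independent of $n$.

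Lemma I.4.3 now gives $d(n-n_1)\leq(r+2)n+c_2$. Letting $n\to\infty$, we get $d\leq r+2$. ∎

### II.3. Finiteness of the centralizer

Let $L/K$ be of Lie type, and let $H$ be the image of $G_L$ in $\operatorname{Aut}(\Delta)$. The image of $G$ modulo $H$ is a virtually pro-$p$ quotient of $\operatorname{Gal}(L/K)$, hence a Lie group. Let $Z\subset\operatorname{Aut}(\Delta)$ be the inverse image of the centralizer of $\rho_X(G_L)$. It is closed and normalized by $G$.

Let $U\subset\Delta$ be open. After a finite extension of $K$, and the corresponding extension of $L$, the group $U$ is $G$-stable and is the fundamental group of a pointed cover $X_U$. Write $zhz^{-1}h^{-1}=\operatorname{Inn}(\delta(z,h))$. The map $\delta$ is continuous on the compact space $Z\times H$, and $\delta(1,h)=1$. So an open subgroup $Z_U$ of $Z$ preserves $U$ and commutes with $H$ modulo inner automorphisms of $U$.

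**Proposition II.3.1.** *If $\psi\in\widehat T$ is generic and of sufficiently large order, then an open subgroup of $Z$ acts trivially on $V_\psi$.*

*Proof.* Let $p^n$ be the order of $\psi$, and let $U\subset\Delta$ be its kernel. We may assume that $G$ and $Z_U$ fix $\psi$. The vectors of $V_\psi$ fixed by an open subgroup of $Z$ form a $G$-stable $\mathbf Q_p(\psi)$-subspace $V'$.

Suppose that $V'\neq V_\psi$. Let $W$ be the largest quotient of $V_\psi/V'$ which is a semisimple $\mathbf Q_p$-representation of $G$. It is positive. It is also a nonzero $\mathbf Q_p(\psi)$-vector space, so $\dim_{\mathbf Q_p}W\geq p^{n-1}(p-1)$.

The image $A$ of $U^{\rm ab}$ in $W$ is a lattice quotient which kills all vectors with finite $Z_U$-orbit. By Proposition I.3.2, the group $H$ acts through a Lie group on the homology of the associated tower over $X_U$. Hence so does $G$. Proposition II.2.1, applied to $X_U$, gives
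$$p^{n-1}(p-1)\leq2+\log_2(p^ne+1).$$
This fails for large $n$. ∎

**Proposition II.3.2.** *The image of $Z$ in $\operatorname{GL}(T)$ is finite.*

*Proof.* Choose $\psi$ as in Proposition II.3.1, with $[\mathbf Q_p(\psi):\mathbf Q_p]\geq4$. Let $U$ be its kernel, and let $A$ be the image of $U^{\rm ab}$ in $V_\psi$. Then $A$ has rank at least $4$ and $A[1/p]$ is positive.

Let $z\in Z$. After replacing it by a power, we may assume that it lies in $Z_U$ and acts trivially on $A$. All but finitely many characters of $A$ are generic for $X_U$ and have large order. By Proposition II.3.1 for $X_U$, the automorphism $z$ has finite order on the corresponding fibres of the Alexander module $M_A$ of $U$.

By Proposition I.2.1, a power of $z$ is trivial on $(M_A/I_AM_A)[1/p]$. This space surjects onto the kernel of $U^{\rm ab}[1/p]\to V_\psi$, which in turn surjects onto $T[1/p]$. So $z$ has finite order on $T$. A torsion subgroup of $\operatorname{GL}(T)$ is finite. ∎

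*Proof of Theorem 2.* Extending the base field can only enlarge the centralizer, and extensions of Lie type remain so under base change. We may therefore assume that we are in the setting of this chapter.

Applying Proposition II.3.2 to each $X_U$ shows that $Z$ has finite image in $\operatorname{GL}(U^{\rm ab})$ for every open characteristic subgroup $U$. Choose such a subgroup $\Delta_0$ of rank at least $4$. The kernel of $Z\to\operatorname{GL}(\Delta_0^{\rm ab})$ has finite index, and it consists of inner automorphisms by Proposition I.2.2. ∎

### II.4. The Grothendieck conjecture

Recall that the automorphism group of a hyperbolic curve over an algebraically closed field of characteristic $0$ is finite. It acts faithfully on $H_1(X,\mathbf Q_p)$ by the Lefschetz formula, since the Euler characteristic is negative. In particular, $(*)$ and its profinite analogue are injective.

*Proof of Theorem 1.* (1) Let $\alpha:\Delta_X\to\Delta_Y$ be a $G_k$-equivariant outer isomorphism. After enlarging $K$ inside $L$ by a finite extension, we may assume that $X_L$ and $Y_L$ descend to $K$. The element $\alpha$ belongs to
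$$\mathcal I=\operatorname{Isom}^{\rm out}_{G_L}(\Delta_X,\Delta_Y),$$
which is a torsor under the centralizer of $\rho_X(G_L)$.

The field $K$ embeds in a finite extension $K'$ of $W(\kappa)[1/p]$, for a sufficiently large algebraically closed field $\kappa$. Theorem 2, applied to $LK'/K'$, shows that $\mathcal I$ is finite.

Since $G_L$ is normal in $G_K$, the group $G_K$ acts continuously on $\mathcal I$. So $\alpha$ is equivariant for an open subgroup of $G_K$. By Mochizuki's theorem, it comes from an isomorphism $f:X_{\bar L}\to Y_{\bar L}$. The scheme of isomorphisms from $X$ to $Y$ is finite over $k$, so $f$ is defined over $\bar k$. Its $G_k$-conjugates all induce $\alpha$, so they are equal by injectivity. Thus $f$ is defined over $k$.

(2) The passage to profinite groups is standard. Let $\widehat\Delta=\pi_1(X_{\bar k})$. By (1), it suffices to show that an automorphism $\alpha$ of $\widehat\Delta$ which commutes with the outer Galois action and is inner on $\Delta_X$ is inner.

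Let $U\subset\widehat\Delta$ be open and characteristic, with associated cover $X_U$. By continuity, $\alpha|_U$ commutes with the outer action on $U$ of an open subgroup of $G_k$. Part (1) applies to finite extensions of $k$. So the action of $\alpha$ on the maximal pro-$p$ quotient of $U$ comes from some $\beta\in\operatorname{Aut}(X_{U,\bar k})$.

By injectivity, $\beta\delta\beta^{-1}=\alpha(\delta)$ for all $\delta\in\widehat\Delta/U$. Hence $\beta$ descends to an automorphism of $X_{\bar k}$. That automorphism is trivial on $H_1(X_{\bar k},\mathbf Q_p)$, so it is the identity. Thus $\beta$ is a deck transformation, and $\alpha$ is inner on $\widehat\Delta/U$. By compactness, $\alpha$ is inner. ∎

**Remark II.4.1.** Neither Theorem 1(1) nor Theorem 2 extends to arbitrary unions of Lie extensions. Let $K/\mathbf Q_p$ be finite, and let $L$ be the fixed field of $\ker\rho_X$. It is the union of the $p$-adic Lie extensions cut out by the nilpotent quotients of $\Delta_X$. The conjecture holds over each of these, but over $L$ every element of the infinite group $\operatorname{Out}(\Delta_X)$ is equivariant. In particular, $\rho_X(G_K)$ is never a $p$-adic Lie group.

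## Appendix A. List of notation

Introduction: $G_k$, $e$, $\Delta_X$, $\rho_X$.

I.1: $\Delta$, $T$, $A$, $d$, $\Lambda_A$, $I_A$, $\widehat A$, $U_n$, $M_A$, $N_A$, $\partial$, $V_\chi$, $R$, $\mathfrak m$, $M$.

I.4: $\mathcal O_A$, $\pi_{\psi,\lambda}$.

II.1: $\Theta$, $T^\circ$, $\theta$, $\|\cdot\|_w$, $\Gamma_0$, $\Gamma(S')$.

II.2: $W_n$, $\mathcal G$, $\mathfrak g$, $\bar{\mathfrak g}$, $\mathbf G$, $A_j$, $\Omega$, $\Sigma$, $\mathfrak t$, $\nu$, $P$, $\nabla_\eta$, $B_\eta$, $\operatorname{wt}(\chi)$.

II.3: $H$, $Z$, $X_U$, $Z_U$.
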